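\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\newcommand{\A}{\mathsf A}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Chern Ricci flat threefolds]{Chern Ricci flat threefolds with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

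\subjclass[2020]{53C55 (primary), 53C25, 53C29, 32Q25 (secondary)}
\keywords{Chern connection; holonomy group; second Chern Ricci curvature; Hermitian-Einstein metric; hyperbolic Dehn filling}

\begin{abstract}
We prove that every finitely presented group is the fundamental group of a compact Hermitian threefold whose first and second Chern Ricci curvatures both vanish and whose Chern holonomy group is $\SU(3)$. Thus the Cheeger-Gromoll and Beauville-Bogomolov theorems have no analogue for these curvatures. In Yau's problem on Hermitian manifolds with special holonomy, nothing can be said about the fundamental group, even when the metric is Hermitian-Einstein with respect to itself. The metrics are obtained by desingularizing Chern flat quotients of $\mathsf{PSL}(2,\C)$ along short elliptic curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

By the theorem of Cheeger and Gromoll \cite{CG}, a compact Ricci flat Riemannian manifold has virtually abelian fundamental group. If its holonomy group is $\SU(n)$ with $n\ge2$, the fundamental group is finite. Yau \cite[Problem 87]{Yau} asked what can be said about a compact Hermitian manifold whose holonomy group, for a connection that may have torsion, is a proper subgroup of $\mathsf U(n)$.

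For the Chern connection, Ni and Zheng \cite{NZ} answered this question when the torsion and the curvature are parallel. The universal cover is then the product of a complex Lie group and a Hermitian symmetric space. They deduced that Ricci flatness implies flatness in this class, and pointed out that the Cheeger-Gromoll theorem is not available for the Chern connection. Ni \cite{Ni} recently extended the structure theory to all metrics with parallel Chern torsion.

In this paper we keep the Ricci flatness and make no assumption on the torsion. In a unitary frame, the \emph{first} and \emph{second} Ricci curvatures of the Chern connection are
$$\Ric^{(1)}_{i\bar j}=\sum_kR_{i\bar jk\bar k},\qquad \Ric^{(2)}_{i\bar j}=\sum_kR_{k\bar ki\bar j}.$$
The equation $\Ric^{(1)}=0$ says that the restricted holonomy lies in $\SU(n)$. It involves only the volume form, and it has a solution in every conformal class when the canonical bundle is trivial. The equation $\Ric^{(2)}=0$, which goes back to Gauduchon \cite{Gau}, is a determined nonlinear elliptic system. It says that the metric is Hermitian-Einstein on the tangent bundle with respect to itself, with Einstein factor zero.

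Compact solutions of this system are scarce; see \cite{ACS,BP}. In complex dimension two they are all K\"ahler, by Gauduchon and Ivanov \cite{GI}. In higher dimensions the standard non-K\"ahler examples are Chern flat manifolds and certain torus bundles over hyperk\"ahler manifolds (cf.\ \cite{Ni}). This might suggest a structure theorem extending that of \cite{NZ}. Our main result shows that the class is topologically unrestricted at the level of $\pi_1$, already in dimension three.

\begin{theorem}\label{main}
Let $\Pi$ be any finitely presented group. Then there is a compact Hermitian manifold $(X,g)$ of complex dimension three such that
\begin{enumerate}
\item $\pi_1(X)\cong\Pi$;
\item $\Ric^{(1)}(g)=\Ric^{(2)}(g)=0$;
\item the holonomy group and the restricted holonomy group of the Chern connection both equal $\SU(3)$.
\end{enumerate}
Moreover $X$ admits no K\"ahler metric, and $b_2(X)$ can be taken arbitrarily large.
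\end{theorem}

By (2) and (3), the tangent bundle of $X$ is stable with respect to the Gauduchon metric conformal to $g$. Taking $\Pi$ trivial, or taking products with simply-connected Ricci flat K\"ahler manifolds, we obtain the following.

\begin{corollary}
Compact simply-connected threefolds with $\Ric^{(1)}=\Ric^{(2)}=0$ and Chern holonomy $\SU(3)$ realize infinitely many homotopy types. For $n=3$ and every $n\geq5$, each finitely presented group is the fundamental group of a compact Hermitian $n$-fold with $\Ric^{(1)}=\Ric^{(2)}=0$ and Chern holonomy in $\SU(n)$.
\end{corollary}

Taubes \cite{Tau} realized every finitely presented group on a compact complex threefold, using twistor spaces. The construction closest to ours is that of Fine and Panov \cite{FP}. They twisted a lattice action on $\mathsf{SL}(2,\C)$ in the manner of Ghys \cite{Ghys} and resolved the quotient, obtaining simply-connected threefolds with trivial canonical bundle. On the metric side, Giusti and Spotti \cite{GS} gave a Kummer construction for balanced metrics with $\Ric^{(1)}=0$. These constructions do not address the equation $\Ric^{(2)}=0$.

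The proof has three parts. In \S2 and \S3 we use hyperbolic Dehn filling to produce a Chern flat orbifold in which the relations of $\Pi$ are carried by very short elliptic curves. A holomorphic surgery along these curves gives a threefold $Y$ with $\pi_1(Y)=\Pi$.

The natural approximate metrics on $Y$ are modeled on the Eguchi-Hanson space. They meet an obstruction of the kind found by Biquard \cite{Biq} for Einstein metrics, and the torsion of the orbifold makes it non-zero. The second part, in \S5, therefore deforms the complex structure of $Y$ so that the resolutions become smoothings. The size of this deformation must be controlled independently of the lengths of the curves.

On a smoothing, the Eguchi-Hanson metrics form a one-parameter family along which the obstruction changes sign. The third part, in \S6, uses this to solve the equation. The last two parts rest on a single linear estimate, proved in \S4.

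We make no claim about the third Chern Ricci curvature $\sum_kR_{k\bar ji\bar k}$ of our metrics. This leaves the following.

\begin{question}
Which groups are fundamental groups of compact Hermitian manifolds on which all three Chern Ricci curvatures vanish?
\end{question}

\section{Chern flat orbifolds with short elliptic curves}

Let $G=\mathsf{PSL}(2,\C)$ and $K=\mathsf{SO}(3)\subset G$. Let $\A\subset K$ be the icosahedral group. It is simple, it is generated by involutions, and each involution lies in a Klein four-subgroup. Its representation $V=\R^3$ is absolutely irreducible, and $V\otimes\C=\mathfrak g$. We write $T'$ for the holomorphic tangent bundle and $\End_0$ for trace-free endomorphisms.

We use the following result of Kawauchi (\cite[Theorem 1.1]{Kaw2}, together with the properties of imitation maps in \cite{Kaw1}).

\begin{theorem}[Kawauchi]\label{kaw}
For every link $\mathsf L$ in a closed connected oriented $3$-manifold $N_0$ there are a link $\mathsf L^*\subset N_0$, whose complement is hyperbolic of finite volume, and a map $(N_0,\mathsf L^*)\to(N_0,\mathsf L)$ with the following properties. It is homotopic to a diffeomorphism of $N_0$. It is a diffeomorphism between tubular neighborhoods of the links and maps exterior to exterior. The map of exteriors lifts to a homology equivalence over every covering.
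\end{theorem}

\begin{proposition}\label{cusped}
There are an oriented hyperbolic $3$-manifold $N$ of finite volume, with arbitrarily many cusps, and a surjection $\rho:\pi_1N\to\A$ such that
\begin{enumerate}
\item[(a)] the quotient of $\pi_1N$ by the normal closure of the peripheral subgroups is $\Pi$;
\item[(b)] $\rho$ maps each peripheral subgroup onto a Klein four-group;
\item[(c)] $H^1(N;V)=0$, where the coefficients are twisted by $\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Pi=F/R$ with $F$ free of finite rank. After adding two generators that lie in $R$, there is a homomorphism $\rho_0:F\to\A$ with $\rho_0(R)=\A$. Every element of $R$ is then a product of elements of $R$ that map to involutions. So $R$ is normally generated by finitely many such elements, and we may use as many as we like.

Represent them by disjoint knots in a connected sum $N_0$ of copies of $S^1\times S^2$ with $\pi_1N_0=F$. Let $\mathsf L$ consist of two parallel copies of each knot, and put $N=N_0\setminus\mathsf L$. Near each knot, $N$ is the product of a twice punctured disc and a circle. The boundary of the disc maps to $1$ under $\rho_0$, and the circle maps to an involution $j$. Send the loops around both punctures to one involution different from $j$ and commuting with it. This defines $\rho$, and (a), (b) hold.

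Suppose that $0\ne u\in H^1(N;V)$. The kernel $R_1$ of $\pi_1N\to F$ is normally generated by meridians. So $\rho(R_1)=\A$, and the quotient of $\pi_1N$ by $R_2=R_1\cap\ker\rho$ is $F\times\A$. Since $H^1(F\times\A;V)=0$, the class $u$ is non-zero on some element of $R_2$. This element is a product of conjugates of meridians and their inverses. Hence it is represented by a knot $C$ that bounds an embedded disc in $N_0$, namely a band sum of meridian discs. A $1/q$ surgery on $C$ returns $N_0$ and changes $\mathsf L$ only inside a ball. Also $\rho$ is trivial on the boundary torus $\Sigma$ of a neighborhood of $C$. So the surgery preserves (a) and (b).

By (b), the cusp tori have no cohomology with coefficients in $V$. Therefore the image $\mathcal I$ of $H^1(N\setminus C;V)$ in $H^1(\Sigma;\R)\otimes V$ is isotropic for the cup product. For a slope $\gamma$, let $l_\gamma\in H^1(\Sigma;\R)$ be a non-zero class vanishing on $\gamma$, and put $V_\gamma=\{v\mid l_\gamma\otimes v\in\mathcal I\}$. The manifold filled along $\gamma$ has $\dim H^1=d+\dim V_\gamma$, with $d$ independent of $\gamma$. By isotropy the subspaces $V_\gamma$ are mutually orthogonal, so at most three are non-zero. The one for the meridian is non-zero because of $u$. Thus some $1/q$ surgery lowers $\dim H^1(N;V)$, and repeating this gives (c).

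Finally apply Theorem \ref{kaw} and pull back $\rho$. Properties (a), (b), (c) and the surjectivity of $\rho$ are preserved.
\end{proof}

The kernel of $H_1(\partial N;\mathbb Q)\to H_1(N;\mathbb Q)$ is Lagrangian, so it is transverse to one of the coordinate Lagrangians. We can therefore choose a basis $\alpha,\beta$ of each peripheral group $\Lambda\cong\Z^2$ so that the $\beta$'s are independent in $H_1(N;\mathbb Q)$. For a large integer $m$ put
$$\varepsilon=1/m,\qquad\mu=\alpha+m\beta,$$
and let $\Gamma$ be the quotient of $\pi_1N$ obtained by killing $2\mu$ at every cusp. By (b), $\ker\rho|_\Lambda=2\Lambda$, so $\rho$ descends to $\Gamma$. For large $m$ the $\mu$'s span the image of $H_1(\partial N;\mathbb Q)$, so $b_1(\Gamma)=b_1(\Pi)$.

Take the basis $e_0=\operatorname{diag}(\frac12,-\frac12)$, $e_1=E_{12}/\sqrt2$, $e_2=E_{21}/\sqrt2$ of $\mathfrak g$. Thurston's Dehn filling theorem (see \cite[Appendix B]{BoPo} and \cite{NeZa}) gives the following for large $m$.
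\begin{itemize}
\item $\Gamma$ is a cocompact lattice in $G$. The orbifold $\mathcal O=\Gamma\backslash\mathbb H^3$ has cone angle $\pi$ along the cores of the fillings and no other singularities.
\item As $m\to\infty$, the cores have disjoint tubes with radii tending to infinity, and the complement of these tubes converges to $N$. The volume of $\mathcal O$ stays bounded.
\item Up to conjugation, $\gamma\in\Lambda$ acts as $\exp(\ell(\gamma)e_0)$. Here $\ell:\Lambda\to\C$ is a homomorphism, $\ell(\mu)=\pi\sqrt{-1}$, and $\varepsilon^{-1}\ell$ converges to an embedding of $\Lambda$ as a lattice.
\end{itemize}

Let $g_0$ be the left-invariant Hermitian metric on $G$ for which $e_0,e_1,e_2$ is unitary. It is Chern flat and right $K$-invariant. Let
$$M=G/\!\sim,\qquad p\sim\gamma\,p\,\rho(\gamma)^{-1}\quad(\gamma\in\Gamma).$$
This is a compact Chern flat orbifold with holonomy group $\A$ and a holomorphic volume form. The group $\Gamma'=\ker\rho$ is torsion free, and $M=(\Gamma'\backslash G)/\A$. The projection $M\to\mathcal O$ is an isomorphism on real cohomology in degrees at most two, so
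\begin{equation}\label{betti}
b_1(M)=b_2(M)=b_1(\Pi).
\end{equation}
The cores have length comparable to $\varepsilon^2$. By the Margulis lemma, every unit ball in $M$ has volume at least $C^{-1}\varepsilon^2$. Here and below $C$ is independent of $m$.

Fix a cusp, and use a left translation to make $\Lambda$ diagonal. For $\gamma\in\{\mu,\mu+\beta\}$ choose $p\in K$ with $p\rho(\gamma)p^{-1}=\exp(\pi\sqrt{-1}e_0)$. Use the coordinates
$$\exp(ze_0)\exp(x_1e_1+x_2e_2)\,p,\qquad x=(x_1,x_2),\quad r=|x|.$$
Then $2\Lambda$ acts by translations in $z$, and $\gamma$ acts by
$$(x,z)\mapsto(-x,z+\delta),\qquad\delta=\ell(\gamma-\mu)=O(\varepsilon).$$
The other two cosets of $2\Lambda$ move $\{x=0\}$ by a definite distance. So for a fixed small $r_0$ we get $k$ disjoint open sets in $M$, two for each cusp, of the form
\begin{equation}\label{U}
U_i=\big(\{r<3r_0\}\times E_i\big)/\Z_2,\qquad E_i=\C/\ell(2\Lambda).
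\end{equation}
The curve $E_i$ has diameter $O(\varepsilon)$ and area comparable to $\varepsilon^2$. The singular set of $M$ consists of the curves $\{r=0\}$ with $\gamma=\mu$.

Put $\xi=x_1\partial_{x_1}-x_2\partial_{x_2}$ and $\lambda=\frac12(x_1dx_2-x_2dx_1)$. Up to $O(r^3)$, the Maurer-Cartan form has $e_0$-component $(1+x_1x_2)dz-\lambda$ and remaining component $dx+\xi(dz-\frac13\lambda)$. Hence
\begin{equation}\label{taylor}
g_0=|dz-\lambda|^2+|dx+\xi\,dz|^2+2\re\big(x_1x_2|dz|^2-\tfrac13\lambda\la\xi,dx\ra\big)+O(r^3).
\end{equation}
The third term has weights $\pm2$ under the circle action $x\mapsto e^{\sqrt{-1}t}x$.

We next need a spectral gap for the Dolbeault Laplacian $\Box$. The following lemma is a quantitative form of the known computation of the Dolbeault cohomology of $\Gamma'\backslash G$ (cf.\ \cite{Akh,Ghys}).

\begin{lemma}\label{low}
There is a universal $\kappa_0>0$ such that every $(0,q)$-eigenform of $\Box$ on $\Gamma'\backslash G$ with eigenvalue less than $\kappa_0$ is right $K$-invariant.
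\end{lemma}

\begin{proof}
Let $X_b=Z_b+\bar Z_b$ be the left-invariant fields given by an orthonormal basis of $\mathfrak k$, with $Z_b$ holomorphic. Let $\nabla$ be the flat Chern connection, and let $\iota_b$ be contraction with $\bar Z_b$. On $(0,q)$-forms the Lie derivatives satisfy $\mathcal L_{Z_b}=\nabla_{Z_b}$ and $\mathcal L_{\bar Z_b}=\db\iota_b+\iota_b\db$, and they commute with $\db$. Therefore
$$\sum\mathcal L_{X_b}^2-\sum\nabla_{Z_b}^2=\db H+H\db,\qquad H=\sum\iota_b(\mathcal L_{\bar Z_b}+2\mathcal L_{Z_b}).$$
The adjoint of $\sum\nabla_{Z_b}^2$ is the Casimir operator $\sum\nabla_{\bar Z_b}^2$. By Whitehead's homotopy formula it equals $\db H'+H'\db$, where $H'=\sum\iota_b\nabla_{\bar Z_b}$.

Let $u$ be a unit eigenform with eigenvalue $\kappa\le1$. Since $K$ commutes with $\Box$, we may assume that $u$ is $K$-isotypic. G\aa rding's inequality bounds $\|\nabla u\|$ by a universal constant, and $\|\db u\|,\|\db^*u\|\le\sqrt\kappa$. As $H$ and $H'$ have order one, $|\la\sum\mathcal L_{X_b}^2u,u\ra|\le C\sqrt\kappa$. For small $\kappa$, the $K$-type of $u$ must be trivial.
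\end{proof}

Pulling back and taking the $(0,q)$-part identifies the de Rham complex of $\Gamma'\backslash\mathbb H^3$ with the $K$-invariant part of the Dolbeault complex. The two Laplacians agree up to a constant factor. Taking $\A$-invariants, we get
\begin{equation}\label{h01}
h^{0,1}(M)=b_1(\Pi).
\end{equation}

\begin{proposition}\label{gap}
On $\Omega^0(M,\End_0T')$ and on $\Omega^{0,1}(M,T')$, the operator $\Box$ has a positive lower bound independent of $m$, for all large $m$.
\end{proposition}

\begin{proof}
Lift an eigensection with small eigenvalue to $\Gamma'\backslash G$, and apply Lemma \ref{low} to its components in the left-invariant frame.

In the first case we obtain eigenfunctions on the closed connected hyperbolic manifold $\Gamma'\backslash\mathbb H^3$. They have mean zero because $\End_0\mathfrak g$ has no $\A$-invariants. The volume is bounded, so Schoen's estimate $\lambda_1\ge C^{-1}\operatorname{vol}^{-2}$ \cite{Sch} gives the bound.

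In the second case, failure would give unit $V$-valued eigen-$1$-forms $u_m$ on $\mathcal O$, along a sequence $m\to\infty$, with eigenvalues tending to zero. By Bochner's formula $\|\nabla u_m\|$ is bounded. Fix a small $t>0$. Let $\Theta$ be the union of the tubes around the cores on whose boundaries $\alpha$ and $\beta$ have displacement comparable to $t$. The complement of $\Theta$ converges to a compact subset of $N$.

On each tube, $V$ is a sum of three non-trivial characters of $\Lambda$, by (b). Each of them is $-1$ on $\alpha$ or on $\beta$. That element is the time-one map of a Killing field which preserves the tube and has $C^1$-norm at most $Ct$ there. Its flow carries the corresponding component of $u_m$ to its negative. Hence
\begin{equation}\label{poin}
\|u_m\|_{L^2(\Theta)}\le Ct\,(\|u_m\|+\|\nabla u_m\|).
\end{equation}
So a subsequence converges to a non-zero closed and coclosed $L^2$ form $u$ on $N$. By (c), $u=df$. The argument for \eqref{poin}, applied on each horospherical torus, shows that $f\in L^2$. Since $N$ is complete, $\|u\|^2=\la f,d^*u\ra=0$, a contradiction.
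\end{proof}

\section{A holomorphic surgery}

Let $B$ be the minimal resolution of $\C^2/\pm1$. The set $U_i\setminus\{r=0\}$ is a principal $E_i$-bundle over $\{0<r<3r_0\}\subset B$. Where $x_1\neq0$ it has the coordinates
$$y_1=x_1^2,\qquad y_2=x_2/x_1,\qquad z'=z-\frac{\delta}{\pi\sqrt{-1}}\log x_1\in E_i.$$
These are well defined and $\Z_2$-invariant, since $2\delta\in\ell(2\Lambda)$. Together with the analogous coordinates where $x_2\ne0$, they extend the bundle over the exceptional curve of $B$. (Such bundles are familiar over K3 surfaces, cf.\ \cite{GP}.)

Let $\widetilde U_i$ be the extended bundle, and let $D_i$ be its restriction to the exceptional curve. Replacing each $U_i$ by $\widetilde U_i$ gives a compact complex manifold $Y$. For $\delta=0$ this is the crepant resolution. For $\delta=\ell(\beta)$ it replaces a smooth elliptic curve by a Hopf surface.

Fix a cut-off function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a small scale $a>0$, the $(1,0)$-form
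\begin{equation}\label{theta}
\theta=dz-\frac{\delta}{\pi\sqrt{-1}}\,\partial\big(\chi(r/a)\log(r^2/a^2)\big)
\end{equation}
is a smooth connection on $\widetilde U_i$. It satisfies $\partial\theta=0$, and it equals $dz$ for $r\ge2a$.

\begin{proposition}\label{Y}
The threefold $Y$ has a holomorphic volume form $\Omega$, Euler number zero, and fundamental group $\Pi$. It has no non-zero holomorphic vector fields, $1$-forms or $2$-forms, and
$$h^{0,2}(Y)\le b_1(\Pi),\qquad b_2(Y)=b_1(\Pi)+k.$$
The cubic form on $H^2(Y;\R)$ vanishes.
\end{proposition}

\begin{proof}
Since $dz\wedge dx_1\wedge dx_2=\frac12dz'\wedge dy_1\wedge dy_2$, the volume form of $M$ extends without zeros. Let $M^*=Y\setminus\bigcup D_i\subset M$. It is finitely covered by the complement of some elliptic curves in $\Gamma'\backslash G$, and each $D_i$ is a torus bundle. So the Euler number is zero. By Hartogs' theorem, a holomorphic tensor on $Y$ gives one on $\Gamma'\backslash G$. It has constant coefficients and is $\A$-invariant. As $\mathfrak g$, $\mathfrak g^*$ and $\Lambda^2\mathfrak g^*$ have no invariants, the vanishing statements follow.

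The group $\pi_1M^*$ is the orbifold fundamental group of $M$. It consists of the pairs of lifts of $(\gamma,\rho(\gamma))$ to $\mathsf{SL}(2,\C)\times\SU(2)$, modulo $\pm(1,1)$. It is a central extension of $\Gamma$ by $\Z_2$. A meridian of $D_i$ is the path $(e^{\sqrt{-1}t}x,\,z+t\delta/\pi)$, $0\le t\le\pi$. So the two divisors of a cusp kill a lift of $\mu$ and a lift of $\mu+\beta$. The commutator of these lifts generates the central $\Z_2$, because distinct commuting involutions of $K$ have anticommuting lifts. Since $\mu$ and $\mu+\beta$ generate $\Lambda$, property (a) gives $\pi_1Y=\Pi$.

In the Gysin sequence
$$H^1(Y)\to H^1(M^*)\to\R^k\to H^2(Y)\to H^2(M^*)$$
we may replace $M^*$ by $M$. The first map is an isomorphism by \eqref{betti}. The last map is onto, since $H^2(M)$ is represented by pull-backs of closed forms on $\mathcal O$ that vanish on the tubes. This gives $b_2(Y)$. These forms have zero products with each other and with the classes $[D_i]$. The $D_i$ are disjoint, and $D_i^3=0$ because the normal bundle is pulled back from a curve. So the cubic form vanishes.

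The structure sheaf of $\{r<3r_0\}\subset B$ has no higher cohomology. By the Leray sequence, every class in $H^{0,1}(Y)$ has a representative equal to $f_i\bar\theta$ on $\{r<r_0\}\subset\widetilde U_i$, with $f_i$ an even holomorphic function of $x$. Replacing $\bar\theta$ by $d\bar z$ gives a $\db$-closed form on $M$. Suppose that this form is $\db u$. Integration over the fibers shows that $f_i=0$. Then $u$ is a holomorphic function of $x$ near $\{r=0\}$, so the original form is exact on $Y$. Hence $h^{0,1}(Y)\le h^{0,1}(M)$. Now use \eqref{h01} and Serre duality.
\end{proof}

We recall the Eguchi-Hanson spaces; see \cite{Kro} and \cite[Chapters 7 and 8]{Joy}. For $0\ne\zeta=(s,c)\in\R\times\C$, let $(B_\zeta,I_\zeta,h_\zeta)$ be the hyperk\"ahler quotient
$$\{(u,v)\in\C^2\times\C^2\mid |u|^2-|v|^2=2s,\ u\cdot v=c\}/\mathsf U(1).$$
The matrix $u\otimes v-\frac c2\operatorname{id}$ maps $B_\zeta$ to an affine quadric. Projection to the asymptotic cone $\C^2/\pm1$ gives a chart at infinity. The following facts are standard.
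\begin{itemize}
\item[(E1)] In this chart, $I_\zeta$ and $h_\zeta$ differ from the flat structures by $O(r^{-4})$, smoothly in $\zeta$. For $t>0$, the space $B_{t\zeta}$ is a rescaling of $B_\zeta$. For fixed $c\neq0$, the complex surface and its chart do not depend on $s$.
\item[(E2)] The curvature of the $\mathsf U(1)$-bundle gives a real primitive $(1,1)$-form $\sigma_\zeta=O(r^{-4})$. It spans the decaying harmonic $2$-forms. There are no non-zero decaying harmonic functions or $1$-forms.
\item[(E3)] Both $B_{(1,0)}$ and $B_{(-1,0)}$ equal $B$, with the same metric and chart, and $\sigma_{(-1,0)}=-\sigma_{(1,0)}$.
\end{itemize}
For small $c$ we identify $B_{(1,c)}$ with $B$ as a smooth manifold, smoothly in $c$ and compatibly with the charts. For $c\ne0$ this identifies every $B_{(s,c)}$ with $B$.

\section{The linear estimate}

From now on $a$ is small and
\begin{equation}\label{eps}
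\varepsilon\le a^4.
\end{equation}
Constants are independent of $a$ and $\varepsilon$, and $o(1)$ refers to $a\to0$. We transplant the structures on $B_\zeta$ to the base of $\widetilde U_i$ by the dilation $x\mapsto x/a$, so that $a^2h_\zeta$ is asymptotic to $|dx|^2$.

Let $w$ be a smooth weight on $Y$, comparable to $a+r$ on each $\widetilde U_i$ and to $1$ elsewhere. A pointwise bound on a tensor is understood to hold for its derivatives $w^j\nabla^j$ as well. Since $d\theta=O(\varepsilon/a^2)$ is supported in $\{r\le2a\}$, the bundle $\widetilde U_i$ has local trivializations in which $\theta-dz=O(\varepsilon/a)$.

Call a Hermitian structure $(J,g)$ on the smooth manifold $Y$ \emph{admissible} if
\begin{itemize}
\item on each \emph{inner region} $\{r\le2a^{1/3}\}$ it is $o(1)$-close, in these trivializations, to the product $(B_\zeta,a^2h_\zeta)\times\C$, with $\zeta=\zeta_i$ in a fixed compact set;
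\item on the \emph{outer region}, the complement of the sets $\{r<a^{2/3}\}$, it is $o(1)$-close to $(M,g_0)$.
\end{itemize}
For an estimate of order $j$ we need this closeness for $j+2$ derivatives. Integrals and inner products use the measure $dv=\varepsilon^{-2}d\mathrm{vol}$. Put
$$\|u\|_j^2=\sum_{l\le j}\int_Yw^{2l-2}|\nabla^lu|^2dv.$$
After rescaling, a ball of radius comparable to $w$ has a local cover of bounded geometry. Its measure is at least $C^{-1}w^4$. The Sobolev inequality on these covers gives
\begin{equation}\label{sob}
w^{l+1}|\nabla^lu|\le C\|u\|_{l+4},\qquad\|u\otimes u'\|_j\le Ca^{-1}\|u\|_j\|u'\|_j\quad(j\ge8).
\end{equation}

Let $S(J,g)$ be the trace-free part of $\Ric^{(2)}$, viewed as an endomorphism of $T'$. We consider two operators $L$:
\begin{itemize}
\item[(I)] $\Box$ on $\Omega^{0,1}(T')$;
\item[(II)] the linearization at $u=0$ of $\mathcal F(u)=e^{u/2}S\big(J,g(e^u\cdot,\cdot)\big)e^{-u/2}$, on trace-free Hermitian endomorphisms $u$.
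\end{itemize}
At a metric with $\Ric^{(2)}=0$, the second operator is $-\sum\nabla_{\bar i}\nabla_iu-\sum u_{j\bar i}R_{i\bar j}$. So on $M$ both operators are those of Proposition \ref{gap}. On $B_\zeta\times\C$ they are half the Hodge Laplacian, on $(2,1)$-forms and on primitive $(1,1)$-forms respectively. There they have the form $\frac12(\nabla^*\nabla+\mathcal R)$, where $\mathcal R$ is linear in the curvature of $h_\zeta$.

By (E2), the decaying $z$-independent kernel on $B_\zeta\times\C$ is spanned by one element, given by $\sigma_\zeta\wedge dz$ in case (I) and by $\sigma_\zeta$ in case (II). We denote it by $\sigma_\zeta$ in both cases. We regard it as an endomorphism, so that its pointwise norm does not change under scaling. Put
$$\sigma_i=a^{-1}\chi(r/a^{1/3})\,\sigma_{\zeta_i},\qquad\nu_i=a^{-2}\chi(r/a)\,\sigma_i,$$
projected to the relevant bundle on $Y$. The numbers $\|\sigma_i\|_j$, $\|w^2\nu_i\|_j$ and $\la\nu_i,\sigma_i\ra$ lie between positive constants.

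\begin{lemma}\label{linear}
For an admissible structure and small $a$, the operator $L^\sharp u=Lu+\sum_i\la u,\nu_i\ra\nu_i$ is invertible. For $j\geq2$,
$$\|u\|_j\le C_j\|w^2L^\sharp u\|_{j-2},\qquad|\la Lu,\sigma_i\ra|\le o(1)\|u\|_1.$$
\end{lemma}

\begin{proof}
We first prove
\begin{equation}\label{coer}
\re\la L^\sharp u,u\ra\ge C^{-1}\|u\|_1^2.
\end{equation}
On either kind of region, replacing the structure by its model changes $\la Lu,u'\ra$ by $o(1)\|u\|_1\|u'\|_1$.

Suppose that $u$ is supported in the outer region. On $M$, Proposition \ref{gap} and G\aa rding's inequality bound $\int(|u|^2+|\nabla u|^2)$ by a multiple of $\la\Box u,u\ra$. Hardy's inequality in the variable $x\in\R^4$ then bounds $\int w^{-2}|u|^2$. This gives \eqref{coer}.

Suppose that $u$ is supported in an inner region. The model form is
$$Q(u)=\tfrac12\int\big(|\nabla u|^2+\la\mathcal Ru,u\ra\big)dv.$$
It is taken for the metric $a^2h_\zeta+|\theta|^2$, with the bundle and connection pulled back from $B_\zeta$. It is $E_i$-invariant. So $Q(u)=Q(u_0)+Q(u_1)$, where $u_0$ is the average of $u$ over $E_i$ and $u_1=u-u_0$.

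The Poincar\'e inequality on the fibers gives $\int|u_1|^2\le C\varepsilon^2\int|\nabla u_1|^2$. Since $|\mathcal R|+w^{-2}\le Ca^{-2}$, it follows from \eqref{eps} that $Q(u_1)\ge C^{-1}\|u_1\|_1^2$.

For $u_0$ we rescale to $a=1$ and work on $B_\zeta$. There $\|\cdot\|_1$ is equivalent to the Dirichlet norm, by Hardy's inequality. Since $\mathcal R=O(r^{-6})$, the form $Q$ is a compact perturbation of half the Dirichlet form. It is non-negative, being a Hodge energy, and its kernel is spanned by $\sigma_\zeta$. Hence $Q(u_0)+|\la u_0,\nu_i\ra|^2\ge C^{-1}\|u_0\|_1^2$, uniformly for $\zeta$ in a compact set.

For general $u$, choose functions $\chi_1,\chi_2$ supported in the inner and outer regions respectively, with $\chi_1^2+\chi_2^2=1$ and $w|\nabla\chi_l|\le C/|\log a|$. Then
$$\re\la L^\sharp u,u\ra=\sum_l\re\la L^\sharp\chi_lu,\chi_lu\ra+o(1)\|u\|_1^2,$$
and \eqref{coer} follows. The Lax-Milgram theorem gives invertibility and the bound for $\|u\|_1$. Interior elliptic estimates on the local covers give the bound for $\|u\|_j$.

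The last inequality holds because $\sigma_\zeta$ is in the kernel of $Q$, while $\sigma_i-a^{-1}\sigma_\zeta$ has norm $o(1)$ on the model.
\end{proof}

\section{Deformation of the complex structure}

Give $Y$ a Hermitian metric that equals $a^2h_{(1,0)}+|\theta|^2$ on $\{r\le\sqrt a\}$, equals $g_0$ outside $\{r<2\sqrt a\}$, and interpolates by a cut-off in between. This structure is admissible to all orders. In this section $L=\Box$, and we put $P=(L^\sharp)^{-1}\db^*$ on $\Omega^{0,2}(Y,T')$. We write $F^p$ for the Hodge filtration on forms.

\begin{lemma}\label{hodge}
For small $a$ the following hold.
\begin{enumerate}
\item Every exact $4$-form in $F^p$ is the differential of a $3$-form in $F^p$.
\item If $f\in\Omega^{0,2}(Y,T')$ is $\db$-exact, then $\db Pf=f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the kernel of $\Box$ on $\Omega^{0,1}(T')$. By Lemma \ref{linear}, the map
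\begin{equation}\label{ev}
\mathcal H\to\C^k,\qquad u\mapsto(\la u,\nu_i\ra)_i
\end{equation}
is injective. By Riemann-Roch, the holomorphic Euler characteristic of $T'$ is $\frac12c_3(Y)=0$. Proposition \ref{Y} and Serre duality give $h^0(T')=h^3(T')=0$. Hence $h^{1,1}=h^2(T')=h^1(T')\le k$. Fr\"olicher's inequality now reads
$$b_2(Y)\le h^{2,0}+h^{1,1}+h^{0,2}\le k+b_1(\Pi)=b_2(Y).$$
So equality holds throughout, and \eqref{ev} is bijective. By duality, $b_4=\sum_{p+q=4}h^{p,q}$. Thus no non-zero differential of the Fr\"olicher spectral sequence ends in total degree four, which is (1).

For (2), put $u=Pf$ and pair the equation $L^\sharp u=\db^*f$ with $\mathcal H$. As \eqref{ev} is onto, all $\la u,\nu_i\ra$ vanish. So $\Box u=\db^*f$, which gives $\db^*(\db u-f)=0$. Since $\db u-f$ is exact, it is zero.
\end{proof}

A small $\varphi\in\Omega^{0,1}(T')$ defines an almost complex structure. It is integrable exactly when $\mathcal N(\varphi)=\db\varphi-\frac12[\varphi,\varphi]$ vanishes. The next result is a quantitative version of the argument of Tian and Todorov \cite{Tian,Tod}, with Lemma \ref{hodge} in place of the $\partial\db$-lemma.

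\begin{proposition}\label{deform}
There is $c_0>0$ with the following property. If $\varphi_0$ is smooth and $\|\varphi_0\|_{30}\le c_0a$, then there is a smooth $\varphi$ which defines a complex structure with trivial canonical bundle and satisfies
$$\|\varphi-\varphi_0\|_{30}\le C\|w\mathcal N(\varphi_0)\|_{29}.$$
\end{proposition}

\begin{proof}
Write $\|\cdot\|=\|\cdot\|_{30}$. Lemma \ref{linear} and \eqref{sob} give
$$\|Pf\|\le C\|wf\|_{29},\qquad\|P[\varphi,\varphi']\|\le Ca^{-1}\|\varphi\|\,\|\varphi'\|.$$
The form $\psi=\varphi_0-P\db\varphi_0$ is $\db$-closed, and $\|\psi\|\le Cc_0a$. For small $c_0$, the equation
\begin{equation}\label{kur}
\varphi(t)=t\psi+\tfrac12P[\varphi(t),\varphi(t)]
\end{equation}
has a solution of norm at most $Cc_0a$ that is holomorphic in $|t|<2$. Applying $L^\sharp$ turns \eqref{kur} into an elliptic equation, so $\varphi(t)$ is smooth. For $\varphi=\varphi(1)$ we have
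$$\varphi-\varphi_0=-P\mathcal N(\varphi_0)+\tfrac12P\big([\varphi,\varphi]-[\varphi_0,\varphi_0]\big),$$
which gives the estimate.

Let $\Omega_t=e^{\iota_{\varphi(t)}}\Omega$. For a function $f$ we have the standard identity (see \cite{LRY})
\begin{equation}\label{ext}
d(f\Omega_t)=e^{\iota_{\varphi(t)}}\big(\db(f\Omega)+\partial\iota_{\varphi(t)}(f\Omega)+\iota_{\mathcal N(\varphi(t))}f\Omega\big).
\end{equation}
Suppose inductively that $\mathcal N(\varphi(t))$ and $d(f_t\Omega_t)$ vanish modulo $t^n$, where $f_t=1+tf_1+\dots+t^{n-1}f_{n-1}$. Let $\mathcal N_n$ and $\Phi$ be their coefficients of $t^n$. By \eqref{ext}, $\Phi$ is an exact form in $F^2$ with $(2,2)$-part $\iota_{\mathcal N_n}\Omega$. Lemma \ref{hodge}(1) shows that $\mathcal N_n$ is $\db$-exact. Hence so is the coefficient of $t^n$ in $[\varphi(t),\varphi(t)]$. Then \eqref{kur} and Lemma \ref{hodge}(2) give $\mathcal N_n=0$. Now $\Phi\in F^3$, so $\Phi=-d(f_n\Omega)$ for some function $f_n$. This completes the induction. Thus every $\varphi(t)$ is integrable, and $d(f_t\Omega_t)=0$ has a formal solution.

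Write $d\Omega_t=\eta_t\wedge\Omega_t$, with $\eta_t$ holomorphic in $t$. The holomorphic sections of the canonical bundle and of its dual are the kernels of the operators $f\mapsto(df\pm f\eta_t)\wedge\Omega_t$. These have injective symbol and depend holomorphically on $t$. So the sets $Z_\pm$ of $t$ for which the kernels are non-zero are analytic subsets of the disc.

At $t=0$ the kernel consists of the constants. Near $t=0$, Lyapunov-Schmidt reduction therefore writes $Z_+$ as the zero set of a holomorphic map. Its Taylor series vanishes, because of the formal solution. So for small $t$ there is a solution $f$ close to $1$, and the canonical bundle is trivial. Both $Z_+$ and $Z_-$ then contain a neighborhood of $0$, and hence the whole disc. At $t=1$ the canonical bundle and its dual both have non-zero sections, so the canonical bundle is trivial.
\end{proof}

On $\widetilde U_i$, consider the almost complex structure whose $(1,0)$-forms are $\theta$ and those of $I_{(1,c)}$. Multiply its Beltrami differential by $\chi(r/r_0)$ and sum over $i$. Call the result $\varphi_0$, and let $J_1$ be the almost complex structure it defines. By (E1), $\varphi_0=O(|c|(a/w)^4)$, so $\|\varphi_0\|_{30}\le C|c|a$. We now \emph{fix} $c\ne0$, independent of $a$, so small that Proposition \ref{deform} applies.

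The tensor $\mathcal N(\varphi_0)$ is $O(a^4)$ on $\{r_0\le r\le2r_0\}$ and $O(\varepsilon/a^2)$ on $\{r\le2a\}$. It vanishes elsewhere. So $\|w\mathcal N(\varphi_0)\|_{29}\le C(a^4+\varepsilon)$. We obtain a complex manifold $X=(Y,J)$ with trivial canonical bundle such that
\begin{equation}\label{J}
\|J-J_1\|_{30}\le Ca^4.
\end{equation}

\section{Chern Ricci flat metrics}

Write \eqref{taylor} as $g_0=g_{\rm fl}+p_1+p_2+O(r^3)$, where $g_{\rm fl}$ is flat and $p_l$ has coefficients of degree $l$ in $x,\bar x$. Then $p_1=2\re(\vartheta\otimes d\bar z)$ for a $(1,0)$-form $\vartheta$ on $\C^2/\pm1$ with linear coefficients.

One-forms on $\C^2/\pm1$ have odd coefficients, so their Laplacian has no indicial root in $(-3,1)$. By (E1), (E2) and the weighted theory of \cite{Bar}, there is a unique harmonic $(1,0)$-form $\vartheta_\zeta=\vartheta+O(r^{-5/2})$ on $B_\zeta$. It depends continuously on $\zeta$. Put $p_{1,\zeta}=2\re(\vartheta_\zeta\otimes d\bar z)$. Let $p_{2,\zeta}=p_2+O(r^{-2})$ be any $z$-independent Hermitian tensor on $B_\zeta\times\C$. Since $Lp_{1,\zeta}=0$, on compact sets we have
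\begin{equation}\label{E}
S\big(h_\zeta+|dz|^2+\tau p_{1,\zeta}+\tau^2p_{2,\zeta}\big)=\tau^2\mathcal E_\zeta+O(\tau^3).
\end{equation}
The corresponding coefficient on the flat cone is zero, because $S(g_0)=0$. Comparing the two gives $\mathcal E_\zeta=O(r^{-7/2})$. Define the obstruction
$$\mathcal B(\zeta)=\int_{B_\zeta}\la\mathcal E_\zeta,\sigma_\zeta\ra.$$
Integration by parts shows that it does not depend on the choice of $p_{2,\zeta}$. It is continuous in $\zeta$, and scaling $\zeta$ multiplies it by a positive number.

\begin{lemma}\label{sign}
We have $\mathcal B(1,0)=-\mathcal B(-1,0)\ne0$. Consequently, $\mathcal B(s_0,c)$ and $\mathcal B(-s_0,c)$ have opposite signs for large $s_0$.
\end{lemma}

\begin{proof}
The equality follows from (E3). The last statement then follows by continuity and scaling. It remains to compute on $(B,h)=(B_{(1,0)},h_{(1,0)})$, where $\xi$ and $\lambda$ extend holomorphically.

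Let $g_\tau$ be the pull-back of $h+|dz|^2$ by the holomorphic bundle map
$$T'B\oplus\C\to T'B\oplus\C,\qquad(v,t)\mapsto(v+\tau t\xi,\ t-\tau\lambda(v)).$$
On a compact set this map is invertible for small $\tau$. The Chern curvature of $g_\tau$ is then conjugate to the curvature $R$ of $h$. For a $(1,0)$-covector $\phi$ pulled back from $B$, inverting the map gives
$$|\phi|^2_{g_\tau}=|\phi|_h^2+\tau^2\big(|\phi(\xi)|^2-2\re(\phi(\xi)\la\lambda,\phi\ra)\big)+O(\tau^3).$$
Therefore
$$S(g_\tau)=\tau^2\big(R(\xi,\bar\xi)+\text{terms of weight }\pm2\big)+O(\tau^3).$$
In particular the coefficient of $\tau$ in $g_\tau$ is harmonic, so it equals $p_{1,\zeta}$. By \eqref{taylor}, we may take for $p_{2,\zeta}$ the coefficient of $\tau^2$ in $g_\tau$ plus a radial cut-off of a tensor of weights $\pm2$. The circle preserves $h$ and $\sigma=\sigma_{(1,0)}$, so terms of non-zero weight do not contribute. Thus
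$$\mathcal B(1,0)=\int_B\la R(\xi,\bar\xi),\sigma\ra.$$

Up to scale, $h=f\,\partial\db\log r^2+(r^4/f)\,|\partial\log r^2|^2$ with $f=\sqrt{1+r^4}$. In a unitary frame adapted to these two summands,
$$R_{1\bar11\bar1}=R_{2\bar22\bar2}=-R_{1\bar12\bar2}=2f^{-3},$$
and the components not obtained from these by the K\"ahler symmetries vanish. In the same frame $\sigma$ is a non-zero constant multiple of $f^{-2}\operatorname{diag}(1,-1)$. So the integrand is a non-zero constant multiple of $f^{-5}(|\xi^1|^2-|\xi^2|^2)$.

The function $(\partial\log r^2)(\xi)=(|x_1|^2-|x_2|^2)/r^2$ has mean square $\frac13$ on each sphere. Likewise $(\partial\db\log r^2)(\xi,\bar\xi)$ has mean $\frac23$. The mean of $|\xi^1|^2-|\xi^2|^2$ is therefore $\frac13(2f-r^4/f)>0$, and $\mathcal B(1,0)\neq0$.
\end{proof}

Fix such an $s_0$. For $s=(s_1,\dots,s_k)\in[-s_0,s_0]^k$ put $\zeta_i=(s_i,c)$. On $\widetilde U_i$ consider the tensor
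\begin{equation}\label{approx}
a^2h_{\zeta_i}+|\theta|^2+2\re(a^2\vartheta_{\zeta_i}\otimes\bar\theta)+(1-\chi(r/a))(g_0-g_{\rm fl}-p_1).
\end{equation}
Here $a^2\vartheta_{\zeta_i}$, transplanted by the dilation, is asymptotic to $\vartheta$. For $r\ge2a$ the tensor \eqref{approx} equals $g_0+O((a/w)^{7/2})$. Join it to $g_0$ using $\chi(r/r_0)$, take the $J_1$-invariant part, and then take the $J$-invariant part. The result is a Hermitian metric $g_s$ on $X$. By \eqref{J} and \eqref{sob}, the structure $(J,g_s)$ is admissible with $26$ derivatives. The complex structure $J$ does not depend on $s$.

\begin{lemma}\label{error}
Uniformly in $s$, we have
$$\|w^2S(J,g_s)\|_8\le Ca^3,\qquad\la S(J,g_s),\sigma_i\ra=a^3\big(v_i\,\mathcal B(s_i,c)+o(1)\big).$$
Here $v_i=\varepsilon^{-2}\operatorname{area}(E_i)$ lies between positive constants.
\end{lemma}

\begin{proof}
The canonical connection extends $S$ to almost Hermitian structures, as a quasi-linear operator of second order in $(J,g)$. By \eqref{J}, replacing $J$ with $J_1$ changes $w^2S$ by $O(a^4)$ in the norm $\|\cdot\|_8$. Replacing $\theta$ with $dz$ in the local trivializations changes $S$ by $O(\varepsilon/a^3)$ on $\{r\le2a\}$. This contributes $O(\varepsilon)$ in the same norm.

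After these replacements, the metric on $\{r\le r_0\}$ is the Ricci flat product metric plus a perturbation of size $O(w)$. The perturbation has a first order part, a second order part and a remainder $O(w^3)$. The first two are rescalings of $p_{1,\zeta_i}$ and of a tensor $p_{2,\zeta_i}$.

Expand $S$ about the product metric. By \eqref{E}, the terms of order at most two add up to $\mathcal E_{\zeta_i}(\cdot/a)$, and the rest is $O(w)$. In the same expansion of $S(g_0)=0$ about $g_{\rm fl}$, the rest is zero. Each ingredient of the first expansion differs from its flat counterpart by the relative amount $O((a/w)^{7/2})$. Hence
$$S=\mathcal E_{\zeta_i}(\cdot/a)+O\big(w(a/w)^{7/2}\big)\qquad\text{on }\{r\le r_0\}.$$
On $\{r_0\le r\le2r_0\}$ we have $S=O(a^{7/2})$, and $S=0$ elsewhere.

The measure of $\{w\le t\}$ is $O(t^4)$ for $t\leq r_0$. So the main term has squared norm at most $C\int_a^1w^2(a/w)^7w^3dw\le Ca^6$. All other terms have norm $O(a^{7/2})$. Since $|\la f,\sigma_i\ra|\le C\|w^2f\|_0$, they contribute $o(a^3)$ to the pairing. A change of variables shows that the main term contributes $a^3(v_i\mathcal B(\zeta_i)+o(1))$.
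\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Take $a$ small and $m\ge a^{-4}$. By Proposition \ref{Y}, the manifold $X$ has fundamental group $\Pi$ and $b_2\ge k$, where $k$ can be arbitrarily large. Its cubic form vanishes, so it has no K\"ahler metric.

Let $\mathcal F_s$ be the map in (II) for $(J,g_s)$, and write $\mathcal F_s(u)=S(J,g_s)+Lu+\mathcal Q(u)$. By \eqref{sob}, for $\|u\|_{10},\|u'\|_{10}\le a^2$,
$$\|w^2(\mathcal Q(u)-\mathcal Q(u'))\|_8\le Ca^{-1}(\|u\|_{10}+\|u'\|_{10})\|u-u'\|_{10}.$$
Lemmas \ref{linear} and \ref{error} and the contraction principle give a solution $u_s$ of
\begin{equation}\label{mod}
\mathcal F_s(u_s)+\sum_i\la u_s,\nu_i\ra\nu_i=0,\qquad\|u_s\|_{10}\le Ca^3,
\end{equation}
which depends continuously on $s$.

Pair \eqref{mod} with $\sigma_i$. The linear term is $o(a^3)$ by Lemma \ref{linear}, and the quadratic term is $O(a^5)$. Hence
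$$\la\nu_i,\sigma_i\ra\la u_s,\nu_i\ra=-a^3\big(v_i\,\mathcal B(s_i,c)+o(1)\big).$$
By Lemma \ref{sign}, the real function $s\mapsto\la u_s,\nu_i\ra$ has opposite signs on the faces $s_i=\pm s_0$ of the cube. The Poincar\'e-Miranda theorem gives a point $s$ at which all $k$ of these functions vanish. There $g'=g_s(e^{u_s}\cdot,\cdot)$ satisfies $S(J,g')=0$, and it is smooth by elliptic regularity.

A conformal change adds to the Chern curvature a multiple of the identity endomorphism. So it preserves the equation $S=0$. Let $g$ be the metric conformal to $g'$ in which a holomorphic volume form of $X$ has norm one. Then $\Ric^{(1)}(g)=0$, and the holonomy group lies in $\SU(3)$. The tensor $\Ric^{(2)}(g)$ is pure trace, and it has the same trace as $\Ric^{(1)}(g)$. So it vanishes, which proves (2).

It remains to prove (3). Parallel transport for $g$ and for $g'$ differ by scalars. Also $g'$ is close to the models in $C^2$, since $u_s=O(a^2)$ by \eqref{sob}. Because $\mathcal O$ converges to $N$, there are finitely many loops of bounded length in $M\setminus\bigcup U_i$ whose holonomies generate $\A$. Their holonomies for $g'$ are $o(1)$-close to these generators. Irreducibility is an open condition, so the holonomy group of $g$ is irreducible on $\C^3$.

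On $\{r\le a\}$, the rescaled curvature endomorphisms of $g$ are $o(1)$-close to those of $B_\zeta\times\C$, which span $\mathfrak{su}(2)$. So the holonomy algebra $\mathfrak h$ is non-abelian. Up to conjugacy it is therefore $\mathfrak{su}(2)$, $\mathfrak u(2)$, $\mathfrak{so}(3)$ or $\mathfrak{su}(3)$. The conjugates of $\mathfrak{so}(3)$ form a compact set of subspaces that does not contain $\mathfrak{su}(2)$, so this case is excluded for small $a$. Each of $\mathfrak{su}(2)$ and $\mathfrak u(2)$ has a unique invariant line. The holonomy group normalizes $\mathfrak h$ and would preserve that line, contradicting irreducibility. Hence $\mathfrak h=\mathfrak{su}(3)$, and the proof is complete.
\end{proof}

\end{document}
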